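\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{remk}[equation]{Remark}
\newtheorem*{quest}{Question}

\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Fin}{Fin}
\newcommand{\GTop}{G\text{-}\mathbf{Top}_*}
\newcommand{\C}{\mathscr C}
\newcommand{\D}{\mathscr D}
\newcommand{\F}{\mathscr F}
\newcommand{\PP}{\mathscr P}
\newcommand{\T}{\mathscr T}
\newcommand{\N}{\mathscr N}
\newcommand{\OO}{\mathscr O}
\newcommand{\bS}{\mathbb S}
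\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\longrightarrow}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{\normalsize\bf INTEGRAL RIGIDITY OF THE\\ EQUIVARIANT STABLE HOMOTOPY CATEGORY}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $G$-equivariant stable homotopy category of a compact Lie group $G$ has only one equivariant model, integrally and after localization at any set of primes. For finite $G$ this settles a conjecture of Patchkoria, who treated the prime $2$. The model only has to be tensored over $G$-spaces. The triangulated equivalence only has to be defined on compact objects and to respect the isomorphism classes of the orbits. For finite $G$ we also show, with no equivariant hypothesis on the model, that the tensor triangulated structure determines the symmetric monoidal $\infty$-category of $G$-spectra.
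\end{abstract}

\section{Introduction}
\setcounter{subsection}{1}

The homotopy category of a stable model category, or of a stable $\infty$-category, is triangulated. It records the homotopy groups of the mapping spectra, but in general not their homotopy types, and inequivalent homotopy theories can have equivalent triangulated categories (see e.g.\ \cite{Schl02}). A theorem of Schwede says that this does not happen for spectra: the stable homotopy category is \emph{rigid}, meaning that all of its models are equivalent. This was proved at the prime $2$ in \cite{Sch01} and integrally in \cite{Sch07}. Roitzheim \cite{Roi07} obtained the same conclusion for $K$-local spectra at the prime $2$. These results suggest the following

\begin{quest} Is the homotopy category of genuine $G$-spectra rigid? \end{quest}

For finite $G$, Patchkoria \cite[Theorem 1.1.1]{Pat16} gave a positive answer at the prime $2$, within the class of equivariant models. He considers a cofibrantly generated, proper model category $\C$ which is enriched, tensored and cotensored over pointed $G$-spaces, and on which the representation spheres act by Quillen equivalences. He assumes given a triangulated equivalence $\Psi$ from the $2$-local $G$-equivariant stable homotopy category to $\Ho(\C)$, together with isomorphisms
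$$\Psi(\Sigma^\infty_+G/H)\cong G/H_+\wedge^{\mathbf L}\Psi(\bS),\qquad H\le G,$$
which commute with restrictions, conjugations and transfers. The conclusion is that $\C$ is equivariantly Quillen equivalent to $2$-local orthogonal $G$-spectra. He conjectured that the integral statement holds as well \cite[Conjecture 1.1.2]{Pat16}. Later, Patchkoria and Roitzheim \cite{PR20} proved a $v_1$-local analogue, again for finite groups and at the prime $2$. Rational rigidity theorems for finite groups, profinite groups and the circle are due to Barnes and Roitzheim \cite{BR14}. We know of no earlier positive result at an odd prime dividing the order of $G$.

In this paper we prove the conjecture, extend it to compact Lie groups, and remove several of its hypotheses. Let $G$ be a compact Lie group. A \emph{$G$-tensored category} is a presentable stable $\infty$-category with an action of the symmetric monoidal $\infty$-category of pointed $G$-spaces which preserves colimits in each variable. A \emph{$G$-equivalence} is an equivalence of modules over pointed $G$-spaces. We write $\Sp_G$ for the $\infty$-category of genuine $G$-spectra and $\Sp_{G,J}$ for its localization at a set of primes $J$. The superscript $c$ denotes compact objects. Our main result is the following.

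\begin{theo}\label{main}
Let $G$ be a compact Lie group, $J$ a set of primes and $\C$ a compactly generated $G$-tensored category. Let
$$\Psi\colon \Ho(\Sp_{G,J})^c\lra \Ho(\C)^c$$
be an equivalence of triangulated categories such that $\Psi(\Sigma^\infty_+G/H)$ is isomorphic to $G/H_+\wedge\Psi(\bS)$ for every closed subgroup $H$ of $G$. Then there is a $G$-equivalence $\Sp_{G,J}\to\C$ which takes $\bS$ to $\Psi(\bS)$.
\end{theo}

The integral case is the one where $J$ consists of all primes. No naturality is required of the isomorphisms, and the representation spheres are not assumed to act invertibly on $\C$. The condition on orbits cannot be omitted (Remark \ref{sharp}). In terms of model categories we obtain the next statement, which contains both the conjecture and the main theorem of \cite{Pat16}. Here $\Sp^O_G$ is the model category of orthogonal $G$-spectra \cite{MM02}, and cofibrant generation is meant in the sense of \cite[Definition 3.3.1]{Pat16}.

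\begin{coro}\label{conj}
Let $G$ be a finite group and $\C$ a cofibrantly generated, proper $\GTop$-model category whose underlying model category is stable. Let $\Psi\colon\Ho(\Sp_G^O)\to\Ho(\C)$ be a triangulated equivalence with $\Psi(\Sigma^\infty_+G/H)\cong G/H_+\wedge^{\mathbf L}\Psi(\bS)$ for all $H\le G$. Then $\C$ and $\Sp^O_G$ are connected by a zigzag of $\GTop$-Quillen equivalences. The same holds with $\Sp_G^O$ replaced by its localization at any prime.
\end{coro}

When $G$ is finite, the action of $G$-spaces can be recovered from the smash product on the homotopy category. This leads to a theorem in which nothing equivariant is assumed about the model. Rigidity questions of this type were studied in the chromatic setting by Balchin, Roitzheim and Williamson \cite{BRW23}.

\begin{theo}\label{monoidal}
Let $G$ be a finite group and $J$ a set of primes. Let $\C$ be a compactly generated, presentably symmetric monoidal stable $\infty$-category whose compact objects contain the unit and are closed under the tensor product. If $\Ho(\C)^c$ and $\Ho(\Sp_{G,J})^c$ are equivalent as tensor triangulated categories, then $\C$ and $\Sp_{G,J}$ are equivalent as symmetric monoidal $\infty$-categories.
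\end{theo}

Theorem \ref{main} is an instance of a general principle (Theorem \ref{reduction}): for any smashing localization of spectra, nonequivariant rigidity implies equivariant rigidity for all compact Lie groups. Combined with Roitzheim's theorem, this principle extends the rigidity theorem of \cite{PR20} in the same way. Let $L_{v_1}\Sp_G$ denote the category of modules in $\Sp_G$ over the inflation of the $K$-local sphere at the prime $2$.

\begin{theo}\label{vone}
Let $G$ be a compact Lie group and $\C$ a $G$-tensored category. Let $\Psi\colon\Ho(L_{v_1}\Sp_G)\to\Ho(\C)$ be a triangulated equivalence with $\Psi(L_{v_1}\Sigma^\infty_+G/H)\cong G/H_+\wedge\Psi(L_{v_1}\bS)$ for all closed subgroups $H$. Then $\C$ is $G$-equivalent to $L_{v_1}\Sp_G$.
\end{theo}

These results do not answer the question above in its strongest form. We do not prove that a model of $\Ho(\Sp_G)$ which comes with neither an action of $G$-spaces nor a tensor product is equivalent to $\Sp_G$. Nor do we prove Theorem \ref{monoidal} for groups of positive dimension.

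The proof of Theorem \ref{main} has two steps. The first shows that the representation spheres act invertibly on $\C$. It follows that $\C$ is the category of modules over a ring $G$-spectrum $E$, and we have to prove that $E$ is the ($J$-local) sphere. The second step rests on the observation that the homotopy groups of geometric fixed points are morphism groups in a Verdier quotient, so that $\Psi$ preserves them. This forces the composite
$$\Ho(\Sp_J)^c\xrightarrow{\ \text{inflation}\ }\Ho(\Sp_{G,J})^c\xrightarrow{\ \Psi\ }\Ho(\Mod_E)^c\xrightarrow{\ \Phi^H\ }\Ho(\Mod_{\Phi^HE})^c$$
to be an equivalence for every $H$. Schwede's theorem then identifies $\Phi^HE$ with the sphere.

Inflation, geometric fixed points and isotropy separation are also the tools of \cite[Sections 6 and 7]{Pat16}. There they reduce the problem to free spectra over the Weyl groups, for which the $2$-primary calculations of \cite{Sch01} have to be carried out anew. The composite above involves no Weyl groups. It therefore lets us quote Schwede's theorem as it stands, and no equivariant version of his odd-primary obstruction theory is needed.

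Section \ref{prel} collects the results that we quote. The two steps of the proof occupy Sections \ref{spheres} and \ref{red}. The statements of this introduction are deduced in Section \ref{proofs}.

\section{Preliminaries}\label{prel}

\subsection{Stable $\infty$-categories}

We use the language of \cite{HA}. Morphism groups in the homotopy category of a stable $\infty$-category are denoted by $[-,-]$, and their graded versions by $[-,-]_*$. Rings are $\mathbb E_1$-rings and modules over them are right modules. We will need Neeman's localization theorem in the following form.

\begin{theo}[{\cite[Theorem 2.1]{Nee92}}]\label{neeman}
Let $\mathcal K$ be a compactly generated triangulated category and $\mathcal L$ the localizing subcategory generated by a set of compact objects. Then $\mathcal L\cap\mathcal K^c$ is the thick subcategory generated by that set. The functor
$$\mathcal K^c/(\mathcal L\cap \mathcal K^c)\lra(\mathcal K/\mathcal L)^c$$
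is fully faithful, and every object of its target is a retract of an object in its image.
\end{theo}

\subsection{$G$-spaces and $G$-spectra}\label{gsp}

Unless we say otherwise, $G$ is a compact Lie group. Subgroups are always closed. Comparing dimensions and numbers of components shows that subgroups satisfy the descending chain condition, so we may argue by induction over them. For the same reason, no subgroup is conjugate to a proper subgroup of itself.

Let $\T_G$ be the $\infty$-category of pointed $G$-spaces. By \cite{Elm83}, it is the $\infty$-category of pointed presheaves on the orbit $\infty$-category $\OO_G$. Representation spheres and products of two orbits admit finite $G$-CW structures \cite{Ill83}.

A \emph{family} $\F$ is a set of subgroups closed under conjugation and passage to subgroups. It has a cofiber sequence
$$E\F_+\lra S^0\lra\wt E\F,$$
where $(E\F)^K$ is contractible for $K\in\F$ and empty otherwise. For a finite subcomplex $B\subset E\F$, let $\wt B$ be the cofiber of $B_+\to S^0$. Then $\wt E\F$ is the filtered colimit of the $\wt B$. Given a subgroup $H$, we write $\F_H$ for the family of conjugates of subgroups of $H$, and $\PP_H$ for the family of conjugates of proper subgroups of $H$.

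The orbits $\Sigma^\infty_+G/H$ are dualizable compact generators of $\Sp_G$. Let $\varepsilon^*\colon\Sp\to\Sp_G$ denote inflation and $\Phi^H\colon\Sp_G\to\Sp$ the geometric fixed points. We use the following standard facts (see \cite[II.9]{LMS}, \cite[V.4]{MM02} and \cite[XVI]{May96}).

\begin{prop}\label{geom}
The functors $\varepsilon^*$ and $\Phi^H$ are symmetric monoidal and preserve colimits, and $\Phi^H\varepsilon^*\simeq\id$. The functors $\Phi^H$, $H\le G$, jointly detect equivalences. There is a natural isomorphism
$$\pi_*\Phi^HY\cong[\Sigma^\infty_+G/H,\wt E\PP_H\wedge Y]_*.$$
\end{prop}

We also need the universal property of $\Sp_G$. It is proved in \cite[Appendix C]{GM23}, on the basis of Robalo's theory of formal inversion \cite[Section 2.1]{Rob15}; see also \cite[Section 4.1]{Cno23}.

\begin{theo}\label{univ}
The functor $\Sigma^\infty\colon\T_G\to\Sp_G$ is initial among maps of presentably symmetric monoidal $\infty$-categories which take all representation spheres to invertible objects. Restriction along it identifies the presentable $\Sp_G$-modules with the full subcategory of those presentable $\T_G$-modules on which all representation spheres act by equivalences.
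\end{theo}

\subsection{Nonequivariant rigidity}

Let $R$ be the image of $\bS$ under a smashing localization of spectra. It is an idempotent commutative ring spectrum, and $\Sp_R=\Mod_R$ is the category of local spectra. Put $R_G=\varepsilon^*R$, and let $\Sp_{G,R}$ be the category of $R_G$-modules in $\Sp_G$. This is a smashing localization of $\Sp_G$, with compact generators $G/H_+\wedge R_G$. If $R$ is the $J$-local sphere $\bS_J$, then $\Sp_{G,R}=\Sp_{G,J}$.

\begin{defi}
We call $R$ \emph{rigid} if the following holds. Whenever $A$ is a ring spectrum and $\Theta\colon\Ho(\Sp_R)\to\Ho(\Mod_A)$ is a triangulated equivalence with $\Theta(R)\cong A$, the maps
$$R\lra R\wedge A\longleftarrow A$$
induced by the units are equivalences. We call $R$ \emph{finitely rigid} if the same conclusion holds for all triangulated equivalences $\Theta\colon\Ho(\Sp_R)^c\to\Ho(\Mod_A)^c$ with $\Theta(R)\cong A$.
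\end{defi}

Schwede proves his theorem in the following local form.

\begin{theo}[{\cite{Sch07}; see \cite{Sch01} for $p=2$}]\label{schwede}
Let $p$ be a prime and $\D$ a stable model category with compactly generated homotopy category. If $\Ho(\D)^c$ is triangulated equivalent to the homotopy category of finite $p$-local spectra, then $\D$ is Quillen equivalent to the model category of $p$-local spectra.
\end{theo}

\begin{coro}\label{sphererigid}
For every set of primes $J$, the ring spectrum $\bS_J$ is finitely rigid.
\end{coro}

\begin{proof}
Let $\Theta\colon\Ho(\Sp_J)^c\to\Ho(\Mod_A)^c$ be a triangulated equivalence with $\Theta(\bS_J)\cong A$. Then $\pi_*A\cong\pi_*\bS_J$. So $A$ is connective and $J$-local, and $\pi_0A=\Z_J$. If $J$ is empty, there is nothing more to prove. Otherwise it suffices to show that the unit $\bS_{(p)}\to A_{(p)}$ is an equivalence for each $p\in J$.

On both sides, the kernel of $p$-localization is generated by the cones of multiplication by the primes $\ell\neq p$ on the free module of rank one. These cones correspond under $\Theta$. By Theorem \ref{neeman} and the uniqueness of idempotent completions \cite{BS01}, we obtain a triangulated equivalence $\Ho(\Sp_{(p)})^c\simeq\Ho(\Mod_{A_{(p)}})^c$. Theorem \ref{schwede}, applied to a model category of $A_{(p)}$-modules, now gives an equivalence of $\infty$-categories $\Mod_{A_{(p)}}\simeq\Sp_{(p)}$.

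It takes $A_{(p)}$ to a finite $p$-local spectrum $Z$ whose endomorphism ring spectrum $DZ\wedge Z$ is $A_{(p)}$. By the K\"unneth and Hurewicz theorems,
$$\sum_i\big(\dim H_i(Z;\FF_p)\big)^2=\dim H_0(A_{(p)};\FF_p)=1.$$
Hence $Z$ is a shift of the $p$-local sphere, and $A_{(p)}\simeq\bS_{(p)}$ as a ring spectrum.
\end{proof}

Let $R$ be the $K$-local sphere at the prime $2$, and let $\Theta\colon\Ho(\Sp_R)\to\Ho(\D)$ be a triangulated equivalence, with $\D$ a stable model category. Roitzheim \cite{Roi07} shows that the functor $-\wedge\Theta(R)\colon\Sp\to\D$ factors through $K$-local spectra and induces a Quillen equivalence. For $\D=\Mod_A$ this reads as follows.

\begin{theo}[{\cite{Roi07}}]\label{roitzheim}
The $K$-local sphere at the prime $2$ is rigid.
\end{theo}

\section{Inverting representation spheres}\label{spheres}

\subsection{Formulation}

We keep the smashing localization $R$ of the previous subsection.

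\begin{defi}
Let $\C$ be a compactly generated $G$-tensored category. A triangulated equivalence $\Psi\colon\Ho(\Sp_{G,R})^c\to\Ho(\C)^c$ \emph{preserves orbits} if
$$\Psi(G/H_+\wedge R_G)\cong G/H_+\wedge\Psi(R_G)$$
for every subgroup $H$.
\end{defi}

In this section and the next we fix such a pair $(\C,\Psi)$ and put
$$X=\Psi(R_G),\qquad X_H=G/H_+\wedge X.$$
The objects $X_H$ generate $\Ho(\C)^c$ as a thick subcategory, so they are compact generators of $\C$. It follows that smashing with a finite pointed $G$-CW complex preserves the compact objects of $\C$. Note that $(\Sp_{G,R},\id)$ is itself such a pair. The goal of this section is

\begin{prop}\label{invert}
For every finite dimensional orthogonal $G$-representation $V$, the functor $S^V\wedge-\colon\C\to\C$ is an equivalence.
\end{prop}

We first prove this for objects concentrated at a single conjugacy class of subgroups, where it holds for formal reasons. To put the conjugacy classes together we use a boundedness property of compact $G$-spectra which is visible in the triangulated category.

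\subsection{Isotropy separation}

For a family $\F$, let $\C_\F$ be the localizing subcategory of $\C$ generated by the $X_H$ with $H\in\F$. An object $Y$ is called \emph{$\F$-local} if $[Z,Y]_*=0$ for all $Z\in\C_\F$.

\begin{lem}\label{isotropy}
Let $\F$ be a family.

{\rm (i)} For every $Y\in\C$, the object $E\F_+\wedge Y$ lies in $\C_\F$ and the object $\wt E\F\wedge Y$ is $\F$-local. Moreover, $Y\in\C_\F$ if and only if $\wt E\F\wedge Y\simeq0$, and $Y$ is $\F$-local if and only if $E\F_+\wedge Y\simeq0$. In particular, both classes are closed under smashing with pointed $G$-spaces.

{\rm (ii)} A compact object $Y$ of $\Sp_{G,R}$ lies in $(\Sp_{G,R})_\F$ if and only if $\Psi Y\in\C_\F$.

{\rm (iii)} There are isomorphisms
$$[Z,\wt E\F\wedge Y]\cong[\Psi Z,\wt E\F\wedge\Psi Y],$$
natural in $Y,Z\in\Ho(\Sp_{G,R})^c$.
\end{lem}

\begin{proof}
(i) The $G$-space $E\F\times G/K$ is built from orbits with isotropy in $\F$. Hence $E\F_+\wedge X_K\in\C_\F$ for all $K$, and therefore $E\F_+\wedge Y\in\C_\F$ for all $Y$. For $H\in\F$ the $G$-space $\wt E\F\wedge G/H_+$ is contractible, so $\wt E\F\wedge-$ annihilates $\C_\F$.

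Now let $Z\in\C_\F$ and $f\colon Z\to\wt E\F\wedge Y$. The composite of $f$ with the equivalence $\wt E\F\wedge Y\to\wt E\F\wedge\wt E\F\wedge Y$ factors through $\wt E\F\wedge Z\simeq0$. So $f=0$, and $\wt E\F\wedge Y$ is $\F$-local. Thus
$$E\F_+\wedge Y\lra Y\lra\wt E\F\wedge Y$$
is the Bousfield localization triangle associated with $\C_\F$. The remaining claims follow.

(ii) By Theorem \ref{neeman}, the compact objects of $\C_\F$ form the thick subcategory generated by the $X_H$ with $H\in\F$, and similarly for $\Sp_{G,R}$. These thick subcategories correspond under $\Psi$.

(iii) By (i), the group $[Z,\wt E\F\wedge Y]$ is the group of morphisms from $Z$ to $Y$ in the Verdier quotient by $(\Sp_{G,R})_\F$. For compact $Y$ and $Z$, Theorem \ref{neeman} allows us to compute it in the Verdier quotient of the compact objects. The same applies to $\C$. By (ii), $\Psi$ induces an equivalence between these two quotients.
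\end{proof}

\subsection{Bounded objects}

The following notion is a variant of the $\F$-nilpotence of Mathew, Naumann and Noel \cite{MNN17}, formulated without reference to a smash product.

\begin{defi}
An \emph{$\F$-map} is a map between compact objects of $\C$ whose cone lies in $\C_\F$. A map $f\colon Z\to Z'$ \emph{kills} an object $Y$ if $f^*\colon[Z',Y]_*\to[Z,Y]_*$ is zero. We say that $Y$ is \emph{$\F$-bounded} if every compact object $Z$ is the source of an $\F$-map which kills $Y$.
\end{defi}

By the octahedral axiom, $\F$-maps are closed under composition. If $Z$ is compact and $B\subset E\F$ is a finite subcomplex, then $Z\to\wt B\wedge Z$ is an $\F$-map.

\begin{lem}\label{bounded}
{\rm (i)} The $\F$-bounded objects form a triangulated subcategory of $\Ho(\C)$.

{\rm (ii)} An object which is both $\F$-bounded and $\F$-local is zero.

{\rm (iii)} If $Y$ is $\F$-bounded and $A$ is a finite pointed $G$-CW complex, then the cotensor $Y^A$ is $\F$-bounded.

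{\rm (iv)} Every compact object of $\C$ which lies in $\C_\F$ is $\F$-bounded.
\end{lem}

\begin{proof}
(i) Closure under shifts is clear. Let $Y_1\to Y_2\to Y_3$ be a cofiber sequence with $Y_1$ and $Y_3$ bounded, and let $Z$ be compact. Choose an $\F$-map $f\colon Z\to Z'$ which kills $Y_1$ and an $\F$-map $g\colon Z'\to Z''$ which kills $Y_3$. For any $u\in[Z'',Y_2]_*$, the class $ug$ lifts to $Y_1$, and so $ugf=0$. Thus $gf$ kills $Y_2$.

(ii) If $Y$ is $\F$-local, then every $\F$-map induces a bijection on $[-,Y]_*$. If $Y$ is also bounded, it follows that $[Z,Y]_*=0$ for all compact $Z$.

(iii) Let $Z$ be compact. Choose an $\F$-map $f\colon A\wedge Z\to Z'$ which kills $Y$, and let $F$ be its fiber. Then $F$ is compact and lies in $\C_\F$. The composite $F\to A\wedge Z\to\wt E\F\wedge A\wedge Z$ is zero by Lemma \ref{isotropy}(i). By compactness, $F\to\wt B\wedge A\wedge Z$ is already zero for some finite subcomplex $B\subset E\F$. So $A\wedge Z\to\wt B\wedge A\wedge Z$ factors through $f$, and hence kills $Y$. By adjunction, $Z\to\wt B\wedge Z$ kills $Y^A$.

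(iv) For a compact object $Y$, the definition of boundedness only involves the triangulated category $\Ho(\C)^c$ and its subcategory $\Ho(\C)^c\cap\C_\F$. By Lemma \ref{isotropy}(ii), we may therefore assume that $\C=\Sp_{G,R}$. Since $Y$ is compact and $\wt E\F\wedge Y\simeq0$, the map $Y\to\wt B\wedge Y$ is zero for some finite subcomplex $B\subset E\F$. The $G$-spectrum $\Sigma^\infty\wt B$ is dualizable, so the adjoint map
$$Y^{\wt B}\simeq D\wt B\wedge Y\lra Y$$
is zero as well. This says that $Z\to\wt B\wedge Z$ kills $Y$ for every $Z$.
\end{proof}

\subsection{A single conjugacy class}

For a subgroup $H$, let $\C[H]$ be the full subcategory of those objects of $\C_{\F_H}$ which are $\PP_H$-local.

\begin{lem}\label{stratum}
The functor $S^V\wedge-$ restricts to a self-equivalence of $\C[H]$.
\end{lem}

\begin{proof}
Put $e=(E\F_H)_+\wedge\wt E\PP_H$. By Lemma \ref{isotropy}(i), the functor $e\wedge-$ takes values in $\C[H]$, and on $\C[H]$ it is naturally equivalent to the identity. The same lemma shows that $S^V\wedge-$ preserves $\C[H]$.

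Since $\C$ is stable, the action of $\T_G$ extends to an action of
$$\N=\T_G\otimes\Sp\simeq\Fun(\OO_G^{\op},\Sp),$$
whose smash product is computed objectwise. Let $\N[H]\subset\N$ consist of the presheaves which vanish on all orbits not isomorphic to $G/H$. The full subcategory $\mathscr G\subset\OO_G$ of orbits isomorphic to $G/H$ is an $\infty$-groupoid. We claim that restriction is an equivalence
$$\N[H]\simeq\Fun(\mathscr G^{\op},\Sp).$$
Indeed, a presheaf vanishes on the orbits with isotropy outside $\F_H$ if and only if it is left Kan extended from the orbits with isotropy in $\F_H$. A presheaf on the latter orbits vanishes on those with isotropy in $\PP_H$ if and only if it is right Kan extended from $\mathscr G$. In both cases the reason is that the relevant comma categories are empty.

This equivalence respects smash products and takes $e$ to the unit. It takes $e\wedge S^V$ to a local system of spectra with fiber the sphere $S^{V^H}$, and such a local system is invertible. Hence there is $P\in\N[H]$ with $P\wedge S^V\simeq e$. Since $e\wedge P\simeq P$, the functor $P\wedge-$ preserves $\C[H]$, and it is the required inverse.
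\end{proof}

\subsection{Proof of Proposition \ref{invert}}

Write $T=S^V\wedge-$ and let $\Omega^V=(-)^{S^V}$ be its right adjoint. Since $T$ preserves compact objects, $\Omega^V$ preserves coproducts. Consequently, the objects $Y$ for which the unit
$$\eta_Y\colon Y\lra\Omega^VTY$$
is an equivalence form a localizing subcategory. We show by induction on $H$ that this subcategory contains $X_H$.

By the induction hypothesis, it contains $\C_{\PP_H}$. Consider the cofiber sequence
\begin{equation}\label{cofseq}
Y'=(E\PP_H)_+\wedge X_H\lra X_H\lra\wt E\PP_H\wedge X_H=Y''.
\end{equation}
Here $Y'\in\C_{\PP_H}$ and $Y''\in\C[H]$. As $\eta_{Y'}$ is an equivalence, the maps $\eta_{X_H}$ and $\eta_{Y''}$ have the same cofiber $Q$.

We first check that $Q$ is $\F_H$-local. Let $Z\in\C_{\F_H}$ and put $Z''=\wt E\PP_H\wedge Z$, an object of $\C[H]$. There is a commutative square
$$\begin{array}{ccc}
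[Z'',Y'']_*&\xrightarrow{\ T\ }&[TZ'',TY'']_*\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
{[Z,Y'']_*}&\xrightarrow{\ T\ }&[TZ,TY'']_*.
\end{array}$$
The vertical maps are bijective, because $Y''$ and $TY''$ are $\PP_H$-local and the fibers of $Z\to Z''$ and $TZ\to TZ''$ lie in $\C_{\PP_H}$. The upper map is bijective by Lemma \ref{stratum}. So the lower map is bijective. By adjunction it is the map induced by $\eta_{Y''}$ on $[Z,-]_*$, and we conclude that $[Z,Q]_*=0$.

On the other hand, $X_H$ and $TX_H$ are compact and lie in $\C_{\F_H}$. By parts (iv), (iii) and (i) of Lemma \ref{bounded}, the objects $X_H$, $\Omega^VTX_H$ and $Q$ are $\F_H$-bounded. Part (ii) of that lemma gives $Q\simeq0$, which completes the induction. Since the $X_H$ generate $\C$, the functor $T$ is fully faithful.

The essential image of $T$ is therefore a localizing subcategory. It contains every $\C[H]$ by Lemma \ref{stratum}. A second induction on $H$, using \eqref{cofseq}, shows that it contains every $X_H$. Hence $T$ is an equivalence. \qed

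\section{Reduction to the trivial group}\label{red}

\subsection{The endomorphism ring of the generator}

By Proposition \ref{invert} and Theorem \ref{univ}, the action of $\T_G$ on $\C$ extends uniquely to an action of $\Sp_G$. In particular there is a colimit preserving functor
$$-\wedge X\colon\Sp_G\lra\C.$$
Let $U$ denote its right adjoint. The next lemma is the equivariant form of the Morita theorem of Schwede and Shipley \cite{SS03}.

\begin{lem}\label{morita}
There are a ring $G$-spectrum $E$ and an equivalence of $\Sp_G$-modules $\C\simeq\Mod_E(\Sp_G)$ which takes $X$ to $E$.
\end{lem}

\begin{proof}
We have $[\Sigma^\infty_+G/H,UY]_*\cong[X_H,Y]_*$. Since the $X_H$ are compact generators, $U$ detects equivalences and preserves colimits. The canonical map $M\wedge UY\to U(M\wedge Y)$ is an equivalence when the $G$-spectrum $M$ is dualizable. Both sides preserve colimits in $M$, so it is an equivalence for all $M$. These are the conditions of the recognition theorem for module categories \cite[Proposition 4.8.5.8]{HA}, which gives the claim with $E=UX$.
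\end{proof}

From now on we identify $\C$ with $\Mod_E(\Sp_G)$.

\subsection{The geometric fixed points of $E$}

Fix a subgroup $H$. Since $\Phi^H$ is symmetric monoidal, $A=\Phi^HE$ is a ring spectrum, and $\Phi^H$ induces an exact, coproduct preserving functor $\C\to\Mod_A$. Let $\Theta$ be the composite
$$\Ho(\Sp_R)^c\xrightarrow{\ \varepsilon^*\ }\Ho(\Sp_{G,R})^c\xrightarrow{\ \Psi\ }\Ho(\C)^c\xrightarrow{\ \Phi^H\ }\Ho(\Mod_A).$$
It is a triangulated functor with $\Theta(R)=A$. Since $R$ generates $\Ho(\Sp_R)^c$ as a thick subcategory, $\Theta$ takes values in $\Ho(\Mod_A)^c$.

\begin{prop}\label{theta}
The functor $\Theta\colon\Ho(\Sp_R)^c\to\Ho(\Mod_A)^c$ is an equivalence. If $\Psi$ is the restriction of a triangulated equivalence $\Ho(\Sp_{G,R})\to\Ho(\C)$, then $\Theta$ is the restriction of a triangulated equivalence $\Ho(\Sp_R)\to\Ho(\Mod_A)$.
\end{prop}

\begin{proof}
Choose an isomorphism $\Psi(G/H_+\wedge R_G)\cong X_H$. For $W\in\Ho(\Sp_R)^c$, Proposition \ref{geom} and Lemma \ref{isotropy}(iii) give isomorphisms
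\begin{align*}
[R,W]\cong\pi_0\Phi^H\varepsilon^*W&\cong[G/H_+\wedge R_G,\ \wt E\PP_H\wedge\varepsilon^*W]\\
&\cong[X_H,\ \wt E\PP_H\wedge\Psi\varepsilon^*W]\\
&\cong\pi_0\Phi^H\Psi\varepsilon^*W\cong[A,\Theta W].
\end{align*}
In the last line we used that $X_H$ is the free $E$-module on $\Sigma^\infty_+G/H$. Each of these isomorphisms is natural in $W$. By the Yoneda lemma, their composite has the form
\begin{equation}\label{yoneda}
f\longmapsto\Theta(f)\circ a
\end{equation}
for a fixed element $a\in[A,A]$.

We claim that $a$ is invertible. By the surjectivity of \eqref{yoneda} for $W=R$, there is $f\in[R,R]$ such that $b=\Theta(f)$ satisfies $ba=1$. For the same reason there is $g\in[R,R]$ with $ab-1=\Theta(g)a$. The ring $[R,R]$ is commutative, so $b$ commutes with $\Theta(g)$. Hence
$$0=b(ab-1)=b\,\Theta(g)\,a=\Theta(g)\,ba=\Theta(g),$$
and so $ab=1$.

It follows that $\Theta\colon[R,W]\to[\Theta R,\Theta W]$ is bijective for all compact $W$. Now consider the compact objects $W'$ such that $\Theta\colon[W',W]\to[\Theta W',\Theta W]$ is bijective for all compact $W$. They form a thick subcategory which contains $R$, so $\Theta$ is fully faithful. Its source is idempotent complete, so its essential image is a thick subcategory. This subcategory contains $A$, and therefore equals $\Ho(\Mod_A)^c$.

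Under the additional hypothesis, $\Theta=\Phi^H\Psi\varepsilon^*$ is defined on all of $\Ho(\Sp_R)$ and preserves coproducts. A coproduct preserving triangulated functor between compactly generated categories is an equivalence as soon as it restricts to an equivalence on compact objects.
\end{proof}

\subsection{The reduction theorem}

\begin{theo}\label{reduction}
Let $G$ be a compact Lie group and $R$ the image of $\bS$ under a smashing localization. Let $\C$ be a compactly generated $G$-tensored category and $\Psi\colon\Ho(\Sp_{G,R})^c\to\Ho(\C)^c$ an orbit preserving triangulated equivalence. Assume one of the following conditions:

{\rm (i)} $R$ is finitely rigid;

{\rm (ii)} $R$ is rigid and $\Psi$ extends to a triangulated equivalence $\Ho(\Sp_{G,R})\to\Ho(\C)$.

\noindent Then $-\wedge\Psi(R_G)\colon\Sp_G\to\C$ factors through the localization $\Sp_G\to\Sp_{G,R}$ and induces a $G$-equivalence $\Sp_{G,R}\to\C$.
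\end{theo}

\begin{proof}
Consider the maps of ring $G$-spectra
$$R_G\lra R_G\wedge E\longleftarrow E.$$
Applying $\Phi^H$ yields the maps $R\to R\wedge\Phi^HE\leftarrow\Phi^HE$. By Proposition \ref{theta}, either of the two conditions implies that these are equivalences for every $H$. Geometric fixed points detect equivalences, so the displayed maps are equivalences. Together with Lemma \ref{morita}, this gives equivalences of $\Sp_G$-modules
$$\C\simeq\Mod_E(\Sp_G)\simeq\Mod_{R_G}(\Sp_G)=\Sp_{G,R}$$
which take $X$ to $R_G$. Under them, $-\wedge X$ becomes the localization functor $-\wedge R_G$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{Equivariant models}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{reduction} with $R=\bS_J$. Condition (i) holds by Corollary \ref{sphererigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vone}]
Let $R$ be the $K$-local sphere at the prime $2$. The existence of $\Psi$ implies that $\C$ is compactly generated, and $\Psi$ restricts to an orbit preserving equivalence on compact objects. Condition (ii) of Theorem \ref{reduction} holds by Theorem \ref{roitzheim}.
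\end{proof}

\begin{remk}\label{sharp}
The condition on orbits in Theorem \ref{main} is necessary, since every $G$-equivalence $\Sp_{G,J}\to\C$ induces an orbit preserving $\Psi$. It is also not automatic. For $G\neq1$, let $\C$ be $\Sp_G$ with pointed $G$-spaces acting through the symmetric monoidal functor $A\mapsto\varepsilon^*\Sigma^\infty A^G$. The homotopy category is unchanged, and the representation spheres act invertibly. But $G_+$ acts as zero, so $\C$ is not $G$-equivalent to $\Sp_G$.

Some assumption on $R$ is needed in Theorem \ref{reduction} as well. For the $K$-local sphere at a prime $p\ge5$ and a finite group of order prime to $p$, exotic equivariant models are constructed in \cite{PR20}.
\end{remk}

\subsection{Model categories}

In this subsection and the next, $G$ is finite. For a model category $\D$, let $\D_\infty$ be the $\infty$-category obtained by inverting the weak equivalences between cofibrant objects. It is cocomplete, and left Quillen functors induce colimit preserving functors \cite[Chapter 7]{Cis19}. If $\D$ is stable and $\Ho(\D)$ is compactly generated, then $\D_\infty$ is presentable \cite[Corollary 1.4.4.2]{HA}. If $\D$ is a $\GTop$-model category or an $\Sp^O_G$-model category, then the tensors pass to the localization and make $\D_\infty$ a module over $\T_G$ or $\Sp_G$, respectively (see \cite[Section 3.2]{Hin16} and \cite[Section 4.1.7]{HA}).

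\begin{proof}[Proof of Corollary \ref{conj}]
The $\infty$-category $\C_\infty$ is a compactly generated $G$-tensored category, and $\Psi$ restricts to an orbit preserving equivalence on compact objects. By Proposition \ref{invert}, the left Quillen functors $S^V\wedge-$ on $\C$ are Quillen equivalences. Thus $\C$ is a $G$-equivariant stable model category in the sense of \cite[Definition 3.1.1]{Pat16}.

For such a model category, cofibrantly generated and proper, \cite[Proposition 3.1.2 and Section 3.5]{Pat16} provides an $\Sp^O_G$-model category $\D$ and a $\GTop$-Quillen equivalence with left adjoint $\Sigma^\infty\colon\C\to\D$. Let $X\in\D$ be a cofibrant object representing $\mathbf L\Sigma^\infty\Psi(\bS)$. We obtain a left $\GTop$-Quillen functor
$$-\wedge X\colon\Sp^O_G\lra\D.$$
The equivalence $\mathbf L\Sigma^\infty\circ\Psi$ preserves orbits, because $\Sigma^\infty$ preserves tensors. By the uniqueness in Theorem \ref{univ}, the action of $\Sp_G$ on $\D_\infty$ which comes from the model structure agrees with the one used in Section \ref{red}. So the functor of $\infty$-categories induced by $-\wedge X$ is the functor of Theorem \ref{reduction}, for $R=\bS$. That functor is an equivalence by Theorem \ref{reduction} and Corollary \ref{sphererigid}. Hence $-\wedge X$ is a Quillen equivalence, and $\C\to\D\leftarrow\Sp^O_G$ is the desired zigzag.

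In the $p$-local case, the morphism groups of $\Ho(\D)$ are $p$-local. Therefore $-\wedge X$ is also a left Quillen functor for the $p$-local model structure on $\Sp_G^O$ \cite[Section 3.7]{Pat16}. The same argument applies with $R=\bS_{(p)}$.
\end{proof}

\subsection{Symmetric monoidal models}

An algebra in a symmetric monoidal category is \emph{separable} if its multiplication has a section as a map of bimodules. We use the following theorem of Ramzi.

\begin{theo}[{\cite[Theorem B]{Ram23}}]\label{ramzi}
Let $\C$ be a stably symmetric monoidal $\infty$-category. Every separable commutative algebra in $\Ho(\C)$ lifts to an object $A$ of $\CAlg(\C)$. For every $B\in\CAlg(\C)$, the space of maps $A\to B$ in $\CAlg(\C)$ is discrete, and it is identified with the set of algebra maps $A\to B$ in $\Ho(\C)$.
\end{theo}

It follows that every diagram of separable commutative algebras in $\Ho(\C)$ lifts to a diagram in $\CAlg(\C)$.

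\begin{proof}[Proof of Theorem \ref{monoidal}]
Put $R=\bS_J$, and let $\Psi\colon\Ho(\Sp_{G,R})^c\to\Ho(\C)^c$ be a tensor triangulated equivalence. We construct an action of $\T_G$ on $\C$ for which $\Psi$ preserves orbits.

Let $\Fin_G$ be the category of finite $G$-sets. For $T\in\Fin_G$, let $R^T$ be the dual of $T_+\wedge R_G$ in $\Sp_{G,R}$. The diagonal of $T$ makes $R^T$ a commutative algebra, contravariantly in $T$, and the canonical maps
\begin{equation}\label{products}
R^T\wedge R^{T'}\lra R^{T\times T'},\qquad R^{T\sqcup T'}\lra R^T\times R^{T'}
\end{equation}
are equivalences. The diagonal is a union of orbits of $T\times T$. So the multiplication of $R^T$ is the projection of the algebra $R^{T\times T}$ onto a direct factor, and $R^T$ is separable (cf.\ \cite{BDS15}). By Theorem \ref{ramzi}, the diagram $T\mapsto\Psi(R^T)$ lifts to a functor
$$\mathscr A\colon\Fin_G^{\op}\lra\CAlg(\C).$$

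The analogues of \eqref{products} for $\mathscr A$ are equivalences, as this can be checked in $\Ho(\C)$. Similarly, $\mathscr A(G/G)$ is the unit and $\mathscr A(\emptyset)$ is zero. Since the tensor product is the coproduct in $\CAlg(\C)$, the functor $\mathscr A$ is symmetric monoidal with respect to the cartesian product of $G$-sets. Its values are dualizable in $\C$, because dualizability is detected in the homotopy category. Forgetting the algebra structures and passing to duals, we get a symmetric monoidal functor $\Fin_G\to\C$ which preserves finite coproducts.

The $\infty$-category of $G$-spaces is obtained from $\Fin_G$ by freely adjoining colimits while keeping the finite coproducts, and $\C$ is pointed. By \cite[Propositions 4.8.1.10 and 4.8.2.11]{HA}, our functor extends to a colimit preserving symmetric monoidal functor
$$L\colon\T_G\lra\C.$$
This makes $\C$ a $G$-tensored category. The object $\Psi(R_G)$ is the unit $\mathbf 1$ of $\C$. As $\Psi$ preserves duals, we have
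$$G/H_+\wedge\mathbf 1=L(G/H_+)\cong D\Psi(R^{G/H})\cong\Psi(G/H_+\wedge R_G).$$
Thus $\Psi$ preserves orbits.

By Proposition \ref{invert}, the objects $L(S^V)$ are invertible. By Theorem \ref{univ}, $L$ extends to a colimit preserving symmetric monoidal functor $\Sp_G\to\C$, whose underlying functor is $-\wedge\mathbf 1$. By Theorem \ref{reduction} and Corollary \ref{sphererigid}, it factors through the symmetric monoidal localization $\Sp_G\to\Sp_{G,J}$, and the resulting symmetric monoidal functor $\Sp_{G,J}\to\C$ is an equivalence.
\end{proof}

\end{document}
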